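\documentclass[11pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\Rep}{\mathbf{Rep}_{\rm f}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\htt}{\operatorname{ht}}

\begin{document}

\title{On the quantum Kazhdan-Lusztig equivalence\\ for the Baxter-Belavin R-matrix}
\author{Claude}
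\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Kazhdan and Lusztig \cite{KL} used the monodromy of the Knizhnik-Zamolodchikov equations to identify a category of modules over an affine Lie algebra with the category of modules over a quantum group. The difference version of these equations, due to Frenkel and Reshetikhin \cite{FR}, has elliptic connection matrices. One therefore expects a second equivalence, between modules over a quantum affine algebra and modules over an elliptic quantum group. For Felder's dynamical elliptic quantum group \cite{Fe}, Etingof and Moura \cite{EM} constructed the expected functor and proved that it is fully faithful after an extension of scalars. Later Gautam and Toledano Laredo \cite{GTL} classified the irreducible objects in a category of dynamical representations defined by half-currents. They also explained that, on a fixed elliptic curve, the spectral parameters have to be confined to a fundamental domain.

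There is an older elliptic quantum group, which has no dynamical parameter. It is attached to Baxter's R-matrix of the eight-vertex model \cite{Ba} and to Belavin's generalization of rank $n$ \cite{Be}. Its truncations are the Sklyanin algebra \cite{Sk} and the generalized Sklyanin algebras \cite{Ch,OF}. Many of its finite dimensional representations have long been known \cite{Sk,Ch,Ha}. Fr\o nsdal \cite{Fr} and Jimbo, Konno, Odake and Shiraishi \cite{JKOS} obtained its R-matrix by twisting that of $U_q(\widehat{\mathfrak{sl}}_n)$. Etingof and Schiffmann \cite{ES} showed that the subcategory generated by its vector representations is equivalent to the corresponding dynamical one.

What has been missing is a proof that there are no other representations. This algebra has no Cartan subalgebra, so its modules have no weights and no highest weight vectors, and the usual method of classification cannot begin. The only complete result known to us is that of Smith and Staniszkis \cite{SS} on the irreducible modules over Sklyanin's original algebra with four generators.

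In this paper we determine the whole category of finite dimensional representations, in every rank. Let $R$ be any of Belavin's R-matrices, with elliptic curve $E$ and parameter $\eta$. Let $\Rep(R)$ be the category of all finite dimensional, meromorphic, generically invertible solutions $L(u)$ of the relation $RLL=LLR$. Let $\cC_S$ be the category of finite dimensional $U_q(\widehat{\mathfrak{sl}}_n)$-modules with spectral parameters in a $q^2$-stable fundamental domain $S$ for $E$.

\medskip
\noindent{\bf Theorem.} Suppose that $\eta$ has infinite order in $E$. There is an exact, fully faithful tensor functor $X\mapsto (X,L_X)$ from $\cC_S$ to $\Rep(R)$. Every indecomposable object of $\Rep(R)$ has the form
$$L(u)=f(u)\,L_X(u)\,g ,$$
where $X\in\cC_S$, $f$ is a meromorphic family of commuting endomorphisms of $X$, and $g$ is one of the $n^2$ Heisenberg matrices. Nonzero morphisms exist only between objects with the same $g$, and they are the morphisms of $U_q(\widehat{\mathfrak{sl}}_n)$-modules which commute with $f$.
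\medskip

Thus, apart from the evident factors $f$ and $g$, the quantum Kazhdan-Lusztig functor for Belavin's R-matrix is an equivalence. The irreducible representations are classified by elliptic Drinfeld polynomials. Their dimensions and extensions are those of the corresponding modules over the quantum affine algebra.

We go on to prove that $L(u)$ is automatically generically invertible in every nontrivial finite dimensional irreducible module over a generalized Sklyanin algebra. This gives the complete list of such modules (Theorem \ref{skl}). For the algebra with $n^2$ generators there are exactly $n^2$ one-parameter families for each dominant weight of $\mathfrak{sl}_n$, and their dimension is given by Weyl's formula. The case $n=2$ is the theorem of \cite{SS}.

The functor is built from the twist of \cite{Fr,JKOS}, and we use Cherednik's fusion procedure \cite{Ch}. The new part is a substitute for highest weight theory. The cokernel of $L(u)$ at a singular point is again a representation, in which one zero of the quantum determinant has moved by $-\eta$. This operation resembles the elementary transformations of difference equations \cite{Bo}, and the translation functors for truncated Yangians \cite{BK}. We repeat it until it stops. A growth estimate and Abel's theorem then force the last representation to be of the form $f(u)g$.


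\section{Representations of Belavin's R-Matrix}

Fix coprime integers $n\ge2$ and $k$, and a number $\tau$ in the upper half plane. Put $\Gamma=\Z+\Z\tau$ and $E=\C/\Gamma$. Fix $\eta\in\C$ whose image in $E$ has infinite order. Let $\vartheta(u)$ be the odd theta function, which has simple zeros at the points of $\Gamma$.

A cocycle $(c_\gamma)_{\gamma\in\Gamma}$ of nowhere vanishing entire functions defines a line bundle $\cL$ on $E$. Its sections are the entire functions with $h(u+\gamma)=c_\gamma(u)h(u)$, and we call them theta functions of degree $\deg\cL$. A nonzero section has $\deg\cL$ zeros in $E$. By Abel's theorem their sum $s(\cL)\in E$ depends only on $\cL$, and it is additive in $\cL$.

Let $V=\C^n$ have the basis $v_j$, $j\in\Z/n$, and put
$$Av_j=e^{-2\pi ij/n}v_j,\qquad Bv_j=v_{j+k},\qquad H=\{A^aB^b:\ 0\le a,b<n\}.$$
The set $H$ is a basis of $\End V$. For $\gamma=a+b\tau$ put $g_\gamma=A^aB^{-b}$. Then $g_\gamma\, g\,g_\gamma^{-1}=\chi_g(\gamma)g$ for $g\in H$, and the $\chi_g$ are the $n^2$ characters of $\Gamma/n\Gamma$.

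Belavin's R-matrix is the entire function $R:\C\to\End(V\otimes V)$ such that
\begin{equation}\label{bel}
\begin{gathered}
R(u+1)=A_1R(u)A_1^{-1},\qquad R(u+\tau)=-e^{-2\pi i(u+\eta/n)}B_1^{-1}R(u)B_1,\\ R(0)=P,
\end{gathered}
\end{equation}
where $P$ is the flip. Expand $R$ in the basis $H$ of the first factor. The first two conditions say that the coefficients are theta functions of degree one, whose zeros differ from $-\eta/n$ by torsion points. These zeros are not at $0$, so \eqref{bel} has exactly one solution. It is Belavin's sum $R(u)=\sum_{g\in H}w_g(u)\,g\otimes g^{-1}$, with $w_g(0)=1/n$, and it commutes with every $g\otimes g$. Replacing $\eta$ by $\eta+n\tau$ multiplies $R$ by $e^{-2\pi iu}$, so we may and do assume that $\eta$ is not real.

An object of $\Rep(R)$ is a finite dimensional vector space $W$ with a meromorphic, generically invertible function $L:\C\to\End(V\otimes W)$ satisfying
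\begin{equation}\label{rll}
R_{12}(u-v)L_1(u)L_2(v)=L_2(v)L_1(u)R_{12}(u-v)
\end{equation}
on $V\otimes V\otimes W$. Morphisms are linear maps which intertwine the operators $L$. This is an abelian tensor category, with $L_{W\otimes W'}=L_{W'}L_W$. We write $\cA(W)\subset\End W$ for the algebra generated by the entries of all $L(u)$.

\begin{ex}\hfill
\begin{enumerate}
\item For $g\in H$, the constant $L=g$ is a one-dimensional representation.
\item A {\bf central function} on $W$ is a meromorphic, generically invertible function $f(u)$ whose values are commuting endomorphisms of the representation $W$. It gives a new representation $W^f=(W,fL)$.
\end{enumerate}
\end{ex}

We have not asked $L$ to be quasi-periodic, because this is automatic.

\begin{lem}\label{per}
For every $W\in\Rep(R)$ there are central functions $c_\gamma$, with values in $\cA(W)$, such that $L(u+\gamma)=c_\gamma(u)\,g_\gamma L(u)g_\gamma^{-1}$ for $\gamma\in\Gamma$.
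\end{lem}

\begin{proof}
Put $L'(u)=g_\gamma^{-1}L(u+\gamma)g_\gamma$. By \eqref{bel} and \eqref{rll},
$$R_{12}(u-v)L'_1(u)L_2(v)=L_2(v)L'_1(u)R_{12}(u-v).$$
At $v=u$ this reads $L_2^{-1}L'_2=L'_1L_1^{-1}$. The left side does not involve the first copy of $V$, and the right side does not involve the second. So both are equal to an operator $c_\gamma(u)\in\cA(W)$. Substituting $L'=Lc_\gamma$ and comparing with \eqref{rll}, we find that $c_\gamma(u)$ commutes with $L(v)$.
\end{proof}


\section{Twisted Representations}

Put
$$q=e^{-\pi i\eta},\qquad p=e^{2\pi i\tau/n},\qquad \zeta=e^{2\pi iu/n},\qquad z=\zeta^n .$$
Then $|q|\ne1$, and $z$ identifies $E$ with $\C^*/p^{n\Z}$.

Let $U=U_q(\widehat{\mathfrak{sl}}_n)$, with Chevalley generators $e_j,f_j$, $j\in\Z/n$. All $U$-modules will be finite dimensional and of type 1. We use the principal gradation, so $X(\zeta)$ is $X$ with $e_j,f_j$ replaced by $\zeta e_j,\zeta^{-1}f_j$. On $V$ the generators act by $e_j=E_{j,j+1}$ and $f_j=E_{j+1,j}$.

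The universal R-matrix has the form
$$\cR=q^{\Omega}\Big(1+(q-q^{-1})\sum_j e_j\otimes f_j+\cdots\Big),$$
where $\Omega\in\mathfrak h\otimes\mathfrak h$ is the canonical element for the Cartan subalgebra of $\mathfrak{sl}_n$. It satisfies $\cR_{12,3}=\cR_{13}\cR_{23}$ and $\cR_{1,23}=\cR_{13}\cR_{12}$. Its value $\cR_{X,Y}(\zeta)$ on $X(\zeta)\otimes Y$ converges near $\zeta=0$ and extends meromorphically to $\C$ (\cite{KS}; \cite[Theorem 2.1]{EM}). By \cite{FR}, $\cR_{V,V}(\zeta)$ is the product of
$$
\bar R(\zeta)=q^{-1/n}\Big((q-q^{-1}z)\sum_aE_{aa}\otimes E_{aa}+\sum_{a\ne b}\big((1-z)E_{aa}\otimes E_{bb}+(q-q^{-1})\zeta^{[b-a]}E_{ab}\otimes E_{ba}\big)\Big)
$$
and a scalar function whose zeros and poles lie over $z\in q^{2\Z}$. Here $[b-a]\in\{1,\dots,n-1\}$ is the residue of $b-a$. The matrix $\bar R$ is singular only for $z=q^{\pm2}$. For $z=q^{-2}$ its kernel is spanned by vectors $v_a\otimes v_b-\lambda_{ab}v_b\otimes v_a$, with $a<b$ and $\lambda_{ab}\neq0$.

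For a subset $S\subset\C^*$ stable under $q^{2\Z}$, let $\cC_S$ be the category of $U$-modules whose composition factors occur in tensor products of modules $V(\zeta)$ with $\zeta^n\in S$. The duals of $V(\zeta)$ are $(n-1)$-st exterior powers, so $\cC_S$ is a rigid tensor category. Its irreducible objects are those for which the roots of the $j$-th Drinfeld polynomial lie in a certain translate of $S$, for each $j$ (see \cite[Chapter 12]{CP}).

We need two facts about $\cR$. They are proved in the appendix.

\begin{lem}\label{sing}\hfill
\begin{enumerate}
\item If $X\in\cC_{S_1}$ and $Y\in\cC_{S_2}$, then $\cR_{X,Y}(\zeta)$ is holomorphic and invertible at every $\zeta$ with $\zeta^nS_1\cap S_2=\emptyset$.
\item On $V(\zeta)\otimes X$ one has $\cR_{21}\cR=1\otimes\mu_X(\zeta)$, where $\mu_X(\zeta)\in\End_U(X)$ commutes with all of $\End_U(X)$.
\end{enumerate}
\end{lem}

Let $T$ be the Hopf automorphism of $U$ which rotates the Dynkin diagram by $k$ steps. It acts on $V$ as conjugation by $B$. Let $\sigma$ be the composition of $T$ with $e_j\mapsto pe_j$, $f_j\mapsto p^{-1}f_j$. A subscript on $T$ or $\sigma$ indicates the tensor factor in which it is applied. Since $k$ is prime to $n$, the operator $T-1$ is invertible on $\mathfrak h$. Hence there is a unique $\Omega'\in\mathfrak h\otimes\mathfrak h$ with $\Omega'=T_1(\Omega+\Omega')$. Put
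\begin{equation}\label{J}
J=\lim_{N\to\infty}(\sigma_1\cR)(\sigma_1^2\cR)\cdots(\sigma_1^N\cR)\,\sigma_1^N(q^{\Omega'}).
\end{equation}
On $X(\zeta)\otimes Y$, consecutive terms of this sequence differ by a factor $1+O(p^N)$, locally uniformly in $\zeta$. So the limit $J_{X,Y}(\zeta)$ is meromorphic on $\C$. It is holomorphic and invertible wherever all the factors are, and it equals $q^{\Omega'}$ at $\zeta=0$. Both $\cR$ and $\Omega'$ are invariant under $\sigma_1\sigma_2$, so
\begin{equation}\label{abrr}
J=\sigma_1(\cR J)=\sigma_2^{-1}(\cR J).
\end{equation}

\begin{prop}\label{twist}
$J$ is a twist: $J_{12,3}J_{12}=J_{1,23}J_{23}$.
\end{prop}

For the rotation by one step this is in \cite{JKOS}. The appendix gives a proof for all $k$.

From now on, $S$ is a $q^{2\Z}$-stable set which contains $1$ and maps bijectively onto $E$. Such sets exist because $\eta$ has infinite order. Since $T$ preserves $\cC_S$, Lemma \ref{sing} has two consequences:
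\begin{itemize}
\item for $X,Y\in\cC_S$, the operator $J_{X,Y}:=J_{X,Y}(1)$ is defined and invertible;
\item for $X\in\cC_S$, the operators $J$ and $J_{21}$ on $V(\zeta)\otimes X$ are holomorphic and invertible at all points with $z\in S$.
\end{itemize}
For $X\in\cC_S$ define
$$L_X(u)=J_{21}^{-1}\,\cR\,J\,\big|_{V(\zeta)\otimes X}.$$

\begin{prop}\label{functor}\hfill
\begin{enumerate}
\item $L_X(u+1)=AL_X(u)A^{-1}$ and $L_X(u+\tau)=\mu_X(\zeta)^{-1}B^{-1}L_X(u)B$.
\item If $X$ is irreducible, then $\cR_{V,X}(\zeta)$ is proportional to a polynomial $\bar R_X(\zeta)$ which vanishes nowhere and has constant term $q^\Omega$. Its leading term is $\kappa z^{m(X)}q^{-\Omega}$ for some $\kappa\in\C^*$ and $m(X)\ge0$. Moreover, $L_X$ is proportional to an entire function $\widehat L_X$ which vanishes nowhere and has the multipliers $c_1=1$, $c_\tau=\kappa^{-1}z^{-m(X)}$.
\item $\widehat L_V$ is a constant multiple of $R$.
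\item $\cF(X)=(X,L_X)$ is an exact tensor functor $\cC_S\to\Rep(R)$, with tensor structure $J_{X,Y}:\cF(X)\otimes\cF(Y)\to\cF(X\otimes Y)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The first formula holds because $V(e^{2\pi i/n}\zeta)$ is obtained from $V(\zeta)$ by conjugation by $A$. On $V(\zeta)\otimes X$, equation \eqref{abrr} gives
$$\cR(p\zeta)J(p\zeta)=B^{-1}J(\zeta)B,\qquad J_{21}(p\zeta)=B^{-1}\cR_{21}(\zeta)J_{21}(\zeta)B .$$
Hence $L_X(u+\tau)=B^{-1}J_{21}^{-1}\cR_{21}^{-1}JB$. Now apply Lemma \ref{sing}(2).

(2) Here $\mu_X$ is a scalar, so $\cR$ is proportional to $\cR_{21}^{-1}$. The first is meromorphic on $\C$ and equals $q^\Omega$ at $0$. The second is meromorphic on $\mathbb P^1\setminus0$ and equals $q^{-\Omega}$ at $\infty$. So the ratios of the entries are rational, which gives $\bar R_X$. By uniqueness $\bar R_X(e^{2\pi i/n}\zeta)=A\bar R_X(\zeta)A^{-1}$, so its degree is divisible by $n$.

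In the products which define $J_{21}^{-1}\cR J$, replace $\cR$ by $\bar R_X$ and $\cR_{21}^{-1}$ by $\bar R_X/\kappa z^{m(X)}$. This changes $L_X$ by a scalar factor, and produces an entire function $\widehat L_X$. The computation in (1) gives its multipliers. Up to normalization, $\widehat L_X$ is the ordered product of the matrices $B^j\bar R_X(p^j\zeta)B^{-j}$, $j\in\Z$. Such a matrix can be singular only if $p^{nj}z\in S$, and this holds for exactly one $j$. So $\widehat L_X$ vanishes nowhere.

(3) We have $\bar R_V=\bar R$, with $m(V)=1$ and $\kappa=-q^{-2/n}=-e^{2\pi i\eta/n}$. So $\widehat L_V$ has the multipliers in \eqref{bel}. Since $\bar R(1)$ is a nonzero multiple of $P$, the same is true of $\widehat L_V(0)$.

(4) By Proposition \ref{twist}, $\cR^J=J_{21}^{-1}\cR J$ satisfies the Yang-Baxter equation and the cabling identities for the twisted coproduct. By (3), the former is \eqref{rll}. The latter say that $J_{X,Y}$ is a morphism, and the twist equation is the axiom of a tensor functor.
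\end{proof}

In particular $L_V=\rho R$ for a scalar function $\rho$. The matrix $R(u)$ is singular exactly for $u\equiv\pm\eta$. The product $R(u)R_{21}(-u)$ is a scalar theta function of degree two, with zeros at $\pm\eta$.

Let $\widetilde\cC_S$ be the category of pairs $(X,f)$, where $X\in\cC_S$ and $f(u)$ is a meromorphic, generically invertible function whose values are commuting elements of $\End_U(X)$. Morphisms are the $U$-linear maps which commute with $f$. For $g\in H$ put
$$\cF_g(X,f)=\big(X,\ f(u)L_X(u)g\big)\in\Rep(R).$$
The theorem of the introduction follows from Proposition \ref{functor} and the next statement.

\begin{thm}\label{main}
The functor $\bigoplus_{g\in H}\cF_g:\bigoplus_{g\in H}\widetilde\cC_S\to\Rep(R)$ is an equivalence of categories.
\end{thm}

The proof occupies the next two sections.


\section{The Quantum Determinant}

Put $\Lambda^2=\ker R(\eta)\subset V\otimes V$. Let $\Lambda^2_{j,j+1}\subset V^{\otimes r}$ be the subspace given by $\Lambda^2$ in the factors $j,j+1$, and define
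$$\Lambda^r=\bigcap_j\Lambda^2_{j,j+1},\qquad \Sym^r=V^{\otimes r}\Big/\sum_j\Lambda^2_{j,j+1}.$$
These spaces are stable under $g^{\otimes r}$ for $g\in H$.

Let $(W,L)$ be any solution of \eqref{rll}. The operator
$$L_1(u)L_2(u-\eta)\cdots L_r(u-(r-1)\eta)$$
preserves each $\Lambda^2_{j,j+1}\otimes W$. It therefore induces operators $L_{\Lambda^r}(u)$ and $L_{\Sym^r}(u)$. It also acts on the Koszul complex
\begin{equation}\label{kos}
0\to\Lambda^r\to\Lambda^{r-1}\otimes\Sym^1\to\cdots\to\Lambda^1\otimes\Sym^{r-1}\to\Sym^r\to0
\end{equation}
tensored with $W$, and on the term $\Lambda^j\otimes\Sym^{r-j}$ it is $L_{\Lambda^j}(u)L_{\Sym^{r-j}}(u-j\eta)$.

We shall also use the two products
\begin{align*}
R^{[r]}(u)&=R_{0r}(u+(r-1)\eta)\cdots R_{02}(u+\eta)R_{01}(u),\\
R_{[r]}(u)&=R_{10}(u)R_{20}(u-\eta)\cdots R_{r0}(u-(r-1)\eta),
\end{align*}
restricted to $V\otimes\Lambda^r$, where $V$ has the index $0$. The second is $L_{\Lambda^r}$ for the representation $(V,R)$. The product $R^{[r]}(u)R_{[r]}(-u)$ is a scalar. Iterating \eqref{rll} gives
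\begin{equation}\label{frll}
R^{[r]}(v-u)L_0(v)L_{\Lambda^r}(u)=L_{\Lambda^r}(u)L_0(v)R^{[r]}(v-u).
\end{equation}

\begin{lem}\label{fus}\hfill
\begin{enumerate}
\item $\dim\Lambda^r=\binom nr$ and $\dim\Sym^r=\binom{n+r-1}r$. The complex \eqref{kos} is exact for $r\ge1$. A generator of $\Lambda^n$ is a nondegenerate element of $\Lambda^j\otimes\Lambda^{n-j}$ for every $j$. The operators $R^{[n]}$ and $R_{[n]}$ are scalars.
\item $R^{[r]}$ vanishes at $0,-\eta,\dots,-(r-2)\eta$, and $R_{[r]}$ vanishes at $\eta,\dots,(r-1)\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $\zeta_j=e^{-2\pi i(j-1)\eta/n}$. The tensor structure of $\cF$ identifies $\cF(V(\zeta_1))\otimes\cdots\otimes\cF(V(\zeta_r))$ with $\cF(V(\zeta_1)\otimes\cdots\otimes V(\zeta_r))$. It carries $\Lambda^2_{j,j+1}$ to the submodule $\ker\bar R_{j,j+1}(\zeta_j/\zeta_{j+1})$. These kernels are the relations of a skew polynomial ring, so the dimensions and the exactness are the usual ones. The $n$-th exterior power on the side of $U$ is the trivial module, and it makes the $j$-th and $(n-j)$-th exterior powers dual to each other. A tensor functor preserves the unit object and duals. This gives the remaining statements, because $R^{[n]}$ is proportional to the $L$-operator of the subrepresentation $\Lambda^n$.

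(2) For $u=-(j-1)\eta$ with $1\le j<r$, the product $R^{[r]}(u)$ contains $R_{0,j+1}(\eta)P_{0j}=P_{0j}R_{j,j+1}(\eta)$. The factors to the right of this preserve $\Lambda^2_{j,j+1}$, so the product is zero. In the same way $R_{[r]}(j\eta)$ contains $R_{j0}(\eta)P_{j+1,0}=P_{j+1,0}R_{j,j+1}(\eta)$.
\end{proof}

The {\bf quantum determinant} is $D(u)=L_{\Lambda^n}(u)\in\cA(W)$. It commutes with $L(v)$ by \eqref{frll}, and it is multiplicative on tensor products. Identify $\Lambda^{n-j}$ with the dual of $\Lambda^j$ by means of a generator of $\Lambda^n$. The definition of $D$ then becomes the Laplace expansion
\begin{equation}\label{lap}
L_{\Lambda^j}(u)\,L_{\Lambda^{n-j}}(u-j\eta)^{t}=D(u),
\end{equation}
where $t$ transposes the exterior power but not $W$.

\begin{ex}\label{delta}
The quantum determinant of $(V,R)$ is $\delta=R_{[n]}$, a theta function of degree $n$. It vanishes at $\eta,\dots,(n-1)\eta$ by Lemma \ref{fus}. It also vanishes at $-\eta$, by \eqref{lap}, since $R(-\eta)$ is singular. These are all its zeros.
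\end{ex}

Call $W\in\Rep(R)$ {\bf integral} if $L$ is entire and the $c_\gamma$ are entire and invertible. In that case $\det L$ and $\det D$ are theta functions. The next lemma compares them on one orbit at a time.

\begin{lem}\label{charge}
Let $W$ be integral, and let $O\subset E$ be an orbit of the translation by $\eta$. Then $\det L$ and $\det D$ have the same number of zeros in $O$.
\end{lem}

\begin{proof}
For $Y=\Lambda^r$ or $\Sym^r$, let $N(Y)$ be the number of zeros of $\det L_Y$ in $O$. Put
$$\lambda(x)=\sum_{j=1}^nN(\Lambda^j)(-x)^j,\qquad \phi(x)=\sum_{r\ge1}N(\Sym^r)x^r .$$
Taking determinants in the exact complexes \eqref{kos}, we get
$$\lambda(x)(1-x)^{-n}+(1-x)^n\phi(x)=0 .$$

Let $C$ be the sum of the orders of the poles of $L^{-1}$ in $O$. The corresponding sum for $L_{\Sym^r}^{-1}$ is at most $Cr$. Hence
$$0\le N(\Sym^r)\le Cr\dim W\dim\Sym^r=O(r^n).$$
So $\phi(x)=-\lambda(x)(1-x)^{-2n}$ has a pole of order at most $n+1$ at $x=1$. This means that $(1-x)^{n-1}$ divides $\lambda$. Since $\lambda(0)=0$ and $\deg\lambda\le n$, we obtain $\lambda(x)=-N(V)\,x(1-x)^{n-1}$. The coefficient of $x^n$ gives $N(\Lambda^n)=N(V)$.
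\end{proof}


\section{Hecke Transformations}

For $W\in\Rep(R)$, let $Z(W)$ be the subalgebra of the center of $\cA(W)$ generated by the values of $D$ and of the $c_\gamma$. Call $W$ {\bf primary} if $Z(W)$ is local. The idempotents of $Z(W)$ split $W$, and each of its subrepresentations, into primary summands.

\begin{lem}\label{norm}
If $W$ is primary, then $W^f$ is integral and primary for some central function $f$ with values in $Z(W)$.
\end{lem}

\begin{proof}
The group $Z(W)^*$ is the product of $\C^*$ and the radical of $Z(W)$, the latter embedded by the exponential. Let $\cM$ be the sheaf of meromorphic functions. The groups $H^1(\Gamma,\cM^*(\C))$ and $H^1(\Gamma,\cM(\C))$ embed in $H^1(E,\cM^*)$ and $H^1(E,\cM)$, which vanish, as they do on any compact Riemann surface. So the cocycle $c_\gamma$ is a coboundary, and we can make all $c_\gamma$ equal to $1$. Then $L$ has finitely many poles modulo $\Gamma$, and a scalar theta function removes them.
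\end{proof}

Let $W\ne0$ be integral and primary. Modulo the radical of $Z(W)$, the function $D$ is a scalar theta function. We denote its divisor on $E$ by $\dv W$. Every nonzero subquotient of $W$ is integral and primary, with the same divisor. By \eqref{lap} with $j=1$, $L$ is invertible outside the support of $\dv W$.

Fix a finite set $\Theta\subset E$ of points in distinct $\eta$-orbits, such that $\dv W$ is supported on $\Theta+\Z_{\ge0}\eta$. If $\dv W=\sum_{b\in\Theta}\sum_{j\ge0}\nu_{b,j}[b+j\eta]$, put $\htt W=\sum j\,\nu_{b,j}$. Call $W$ {\bf terminal} if $L$ is invertible at every point not lying over $\Theta$.

\begin{prop}\label{term}
Let $W$ be terminal.
\begin{enumerate}
\item $\dv W=\sum_{b\in\Theta}\nu_b\big([b]+[b+\eta]+\dots+[b+(n-1)\eta]\big)$ for some $\nu_b\ge0$.
\item There is a central function $f$ with values in $Z(W)$ such that $f^{-1}L$ is entire and everywhere invertible.
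\item $L(u)=g\otimes f_0(u)$ for some $g\in H$ and some function $f_0$ with commuting values in $\End W$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We may replace $W$ by a composition factor, so that $D$ and the $c_\gamma$ are scalars. By the definition of $D$, we have $\nu_{b,j}=0$ for $j\ge n$. For $0\le j<n$ consider \eqref{lap} near $u=b+j\eta$. The first factor is invertible there. So $\nu_{b,j}$ is the order of vanishing of the matrix $L_{\Lambda^{n-j}}$ at $b$. Now $L_{\Lambda^{r+1}}(u)$ is a restriction of $L_{\Lambda^r}(u)L_{r+1}(u-r\eta)$, so it vanishes at least to the same order as $L_{\Lambda^r}(u)$. Therefore
\begin{equation}\label{mono}
\nu_{b,0}\ge\nu_{b,1}\ge\dots\ge\nu_{b,n-1}.
\end{equation}

Let $d=\dim W$, and let $\cL$ be the line bundle, of degree $m$ say, defined by the $c_\gamma$. Then $\det L$ is a section of $\cL^{nd}$. By Lemma \ref{charge}, its divisor is $d\sum_{b,j}\nu_{b,j}[b]$. The function $D$ is a section of the product of the translates of $\cL$ by $0,\eta,\dots,(n-1)\eta$. So $\sum\nu_{b,j}=nm$, and Abel's theorem gives
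$$d\sum_{b,j}\nu_{b,j}\,b=nd\,s(\cL),\qquad \sum_{b,j}\nu_{b,j}(b+j\eta)=n\,s(\cL)+m\binom n2\eta .$$
We subtract the first equation from $d$ times the second. Since $\eta$ has infinite order, it follows that
$$\sum_{b\in\Theta}\ \sum_{j=0}^{n-1}\Big(j-\frac{n-1}2\Big)\nu_{b,j}=0 .$$
By \eqref{mono}, each inner sum is at most $0$, with equality only if $\nu_{b,j}$ does not depend on $j$. This proves (1).

(2) We return to a general terminal $W$, and write $Z=Z(W)$. By \eqref{lap} with $j=n-1$, the function $D(u+(n-1)\eta)^{-1}L(u)$ is holomorphic near each $b\in\Theta$. By (1) and Lemma \ref{charge}, the determinants of $L(u)$ and of $D(u+(n-1)\eta)$ on $V\otimes W$ both vanish at $b$ to order $n\nu_b\dim W$. So this function is invertible at $b$.

By the Weierstrass preparation theorem, $D(u+(n-1)\eta)$ is near $b$ a unit times a monic polynomial over $Z$, which is congruent to $(u-b)^{\nu_b}$ modulo the radical. Let $C_b$ be the companion matrix of this polynomial. Then $f(u)=\prod_b\det_Z\vartheta(u-C_b)$ has the required property.

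(3) Write $f^{-1}L=\sum_{g\in H}g\otimes F_g(u)$. The multipliers of $f^{-1}L$ are entire and invertible, with values in $Z$. Modulo the radical they define a line bundle $\cL_0$, which has degree zero because $\det(f^{-1}L)$ has no zeros. Filter $\End W$ by the powers of the radical of $Z$. If $F_g\ne0$, its leading term gives a nonzero section of $\cL_0\otimes\chi_g$, so this bundle is trivial. The bundles defined by the characters $\chi_g$ are pairwise non-isomorphic, so this happens for only one $g$. Thus $L=g\otimes f_0$. Since $R$ commutes with $g\otimes g$, equation \eqref{rll} says that the values of $f_0$ commute.
\end{proof}

We now show how to move towards a terminal representation. Take a point of the support of $\dv W$ which is not in $\Theta$, and let $b\in\C$ be a lift of it with $e^{2\pi ib}\in S$. We call such $b$ {\bf movable}, choosing one lift for each point. The {\bf Hecke transform} of $W$ at $b$ is the finite dimensional space
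$$W_b=\operatorname{coker}\Big(L(u):(V\otimes W)[[u-b]]\to(V\otimes W)[[u-b]]\Big).$$
It is zero exactly when $L(b)$ is invertible. Since $L(u)$ is injective on power series, the snake lemma shows that $K\mapsto K_b$ is exact on the subquotients $K$ of $W$.

Put $V_b=V(\zeta)\otimes\C[u]/(u-b)^M$, where $\zeta=e^{2\pi iu/n}$ and $M$ is large. This is an object of $\cC_S$, and there is a natural surjection $\pi_b:W\otimes V_b\to W_b$. The variable $u$ acts on $W_b$, and $u-b$ acts nilpotently. Give the index $1$ to the copy of $V$ in the definition of $W_b$. By \eqref{rll}, the operator $R_{01}(v-u)L_0(v)$ preserves the image of $L_1(u)$. So we can define on $V\otimes W_b$
$$L_b(v)=\vartheta(v-u)^{-1}R_{01}(v-u)L_0(v).$$

\begin{lem}\label{hecke}
If $W_b\ne0$, then $(W_b,L_b)$ is an integral primary representation, and
$$\dv W_b=\dv W-[b]+[b-\eta].$$
The map $\pi_b$ is a morphism $W\otimes\cF(V_b)\to W_b^{\varphi}$, where $\varphi(v)=\rho(v-u)\vartheta(v-u)$.
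\end{lem}

\begin{proof}
The $L$-operator of $W\otimes\cF(V_b)$ is $\rho(v-u)R_{01}(v-u)L_0(v)$. So $W_b$ is a representation and $\pi_b$ is a morphism. Substituting $v=u$ in $R_{01}(v-u)L_0(v)$ gives $P_{01}L_0(u)=L_1(u)P_{01}$, which is zero on the cokernel. Hence the induced operator is divisible by $v-u$, and $L_b$ is holomorphic at $v=b$. By quasi-periodicity it is entire. Its multipliers are entire and invertible, and its quantum determinant is
$$D(v)\,\delta(v-u)\prod_{j=0}^{n-1}\vartheta(v-u-j\eta)^{-1}.$$
All these functions take values in the local algebra generated by $u$ and the image of $Z(W)$. The formula for the divisor follows from Example \ref{delta}.
\end{proof}

Thus $\dv W_b$ is still supported on $\Theta+\Z_{\ge0}\eta$ and has the same degree as $\dv W$, while $\htt W_b=\htt W-1$. Since $\cF$ is a tensor functor, $\cF(V_b^*)$ is dual to $\cF(V_b)$. The maps $\pi_b$ therefore give a morphism
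\begin{equation}\label{iota}
\iota:W\to\bigoplus_{b\text{ movable}}W_b^\varphi\otimes\cF(V_b^*),
\end{equation}
whose kernel consists of those $w$ for which $\pi_b(w\otimes V_b)=0$ for all $b$.

\begin{prop}\label{emb}
If $W$ is not terminal, then no nonzero subquotient of $W$ is terminal, and $\iota$ is injective.
\end{prop}

\begin{proof}
By Proposition \ref{term}, a terminal representation has height equal to $\frac{n-1}2$ times the degree of its divisor. If $W$ is not terminal, then some $W_b$ is nonzero. Repeating the construction, we reach a nonzero terminal representation whose divisor has the same degree and whose height is smaller. So $\htt W>\frac{n-1}2\deg\dv W$. All nonzero subquotients of $W$ have the same divisor as $W$, which proves the first claim.

If $K=\ker\iota$, then $K_b=\pi_b(K\otimes V_b)=0$ for all movable $b$. So $K$ is terminal or zero, and hence it is zero.
\end{proof}

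\begin{proof}[Proof of Theorem \ref{main}]
We first describe the above constructions for $W=\cF_g(X,f)$. The quantum determinant of $L_X$ is $1$, because it is the value of $\cR^J$ with a trivial module in the first factor. Together with Proposition \ref{functor}(1), this shows that $Z(W)$ lies in the commutative subalgebra of $\End_U(X)$ generated by the values of $f$ and $\mu_X$. So passing to primary summands and applying Lemma \ref{norm} keep us in the image of $\cF_g$.

Suppose then that $W$ is integral and primary. We claim that:
\begin{enumerate}
\item[(a)] if $W$ is terminal, then $X$ is a trivial $U$-module;
\item[(b)] for movable $b$, $W_b\cong\cF_g(X_b,f/\varphi)$ for a quotient $X_b$ of the $U$-module $X\otimes V_b$, and $\pi_b$ is the quotient map composed with $J_{X,V_b}$.
\end{enumerate}

To prove (a), choose a composition series of $X$ which is stable under $f$ and $\mu_X$. These act by scalars on each factor $X'$. By Proposition \ref{term}(2), the matrix $\widehat L_{X'}$ is everywhere invertible, so $m(X')=0$. Then $q^{\Omega}$ is proportional to $q^{-\Omega}$ on $V\otimes X'$, so all weights of $X'$ are zero. Hence all weights of $X$ are zero, and $X$ is trivial.

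To prove (b), recall that $L(u)=f(u)J_{21}^{-1}\cR Jg$, and that $J$ and $J_{21}$ are holomorphic and invertible at $b$. So $f(u)\cR$ is holomorphic at $b$, and $J_{21}$ carries the image of $L(u)$ onto the image of $f(u)\cR$. Followed by the flip, $f(u)\cR$ is a $U$-linear map $V(\zeta)\otimes X\to X\otimes V(\zeta)$ over $\C[[u-b]]$. We take $X_b$ to be its cokernel.

\medskip
{\it Step 1. Every subrepresentation $K$ of $W=\cF_g(X,f)$ is a $U$-submodule of $X$.}

We may assume that $W$ is integral and primary, and we use induction on $\htt W$. If $W$ is terminal, the claim follows from (a). Otherwise Proposition \ref{emb}, applied to $W/K$, gives
$$K=\{w\in W:\ \pi_b(w\otimes V_b)\subset K_b\ \text{ for all movable }b\}.$$
By (b) and induction, $K_b$ is a $U$-submodule of $X_b$. Let $\psi_b:X\otimes V_b\to X_b/K_b$ be the quotient map, and let $\psi_b^\vee:X\to(X_b/K_b)\otimes V_b^*$ be its adjoint. The formula above says that $K$ is the common kernel of the adjoints of the maps $\psi_bJ_{X,V_b}$ in $\Rep(R)$. A tensor functor preserves adjoints, so these are the maps $J^{-1}\psi^\vee_b$. Thus $K=\bigcap_b\ker\psi_b^\vee$, which is a $U$-submodule.

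\medskip
{\it Step 2. The functor is fully faithful.}

Since $K$ in Step 1 is stable under both $L$ and $L_X$, it is stable under $f$. So the image of $\cF_g$ is closed under subquotients. The graph of a morphism $\cF_g(X,f)\to\cF_g(X',f')$ is a subrepresentation of the direct sum. Hence the morphism is $U$-linear and commutes with $f$.

Suppose that a nonzero representation lies in the images of both $\cF_g$ and $\cF_{g'}$. We may take it to be integral and primary. By (b), the same is true of its Hecke transforms, and so of some nonzero terminal representation. By (a), the $L$-operator of the latter has both of the forms $g\otimes f$ and $g'\otimes f'$. So $g=g'$. It follows that for $g\ne g'$ the two images have no irreducible object in common, and there are no nonzero morphisms between them.

\medskip
{\it Step 3. The functor is essentially surjective.}

Let $\mathcal I$ be its essential image. By Step 2, $\mathcal I$ is closed under subobjects and under the operation $W\mapsto W^f$. It is also closed under tensoring on the right with any $\cF(Y)$, since $J_{X,Y}$ identifies $\cF_g(X,f)\otimes\cF(Y)$ with $\cF_g(X\otimes Y,f\otimes1)$.

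By Lemma \ref{norm}, it is enough to show that every integral primary $W$ lies in $\mathcal I$. We use induction on $\htt W$. If $W$ is terminal, this is Proposition \ref{term}(3). Otherwise every $W_b$ lies in $\mathcal I$, so the target of \eqref{iota} lies in $\mathcal I$. By Proposition \ref{emb}, $W$ is a subobject of it.
\end{proof}

\begin{cor}\label{irr}
The irreducible objects of $\Rep(R)$, taken up to multiplication of $L$ by a scalar function, are in bijection with the pairs consisting of an element of $H$ and an $(n-1)$-tuple of effective divisors on $E$. The representation attached to such a pair is $\cF_g(X,1)$, where $X\in\cC_S$ is the irreducible module whose Drinfeld polynomials have these divisors as the images of their roots.
\end{cor}

In particular, the dimensions of the irreducible representations can be computed by the Kazhdan-Lusztig type algorithm for $U$ (see \cite{Na}).


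\section{Evaluation Representations and Sklyanin Algebras}

Fix a line bundle $\cL$ of degree $m\ge1$ on $E$, with multipliers $c_\gamma$. The entire functions $\ell:\C\to\End V$ with $\ell(u+\gamma)=c_\gamma(u)g_\gamma\ell(u)g_\gamma^{-1}$ form a space of dimension $n^2m$. Let $\ell_a$ be a basis of it. The {\bf generalized Sklyanin algebra} $\cS_m$ has generators $S_a$, subject to the quadratic relations which say that $L(u)=\sum_a\ell_a(u)\otimes S_a$ satisfies \eqref{rll}. For $m=1$ it is the algebra of \cite{Ch}, and for $m=1$, $n=2$ it is that of \cite{Sk}. The trivial module is $\C$, with all $S_a$ acting by zero.

Nothing in this definition requires $L$ to be invertible. So before applying Theorem \ref{main} we must exclude degenerate modules.

\begin{thm}\label{nondeg}
In every nontrivial finite dimensional irreducible $\cS_m$-module $W$, the operator $L(u)$ is generically invertible.
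\end{thm}

\begin{proof}
The quantum determinant $D$ is a scalar on $W$. By \eqref{lap}, it is enough to show that $D\neq0$. Suppose that $D=0$, and let $r$ be the largest integer with $L_{\Lambda^r}\ne0$. Then $1\le r<n$. Let $\mathcal N\subset\End W$ be the span of the entries of all $L_{\Lambda^r}(u)$. By \eqref{frll}, $\mathcal NW$ is a submodule, so $\mathcal NW=W$. We will get a contradiction by showing that $\mathcal N$ generates a nilpotent algebra.

For $1\le j<n$ put
$$\tilde R^{[j]}(u)=R^{[j]}(u)\prod_{l=0}^{j-2}\vartheta(u+l\eta)^{-1}.$$
By Lemma \ref{fus}(2), this function is entire, with scalar multipliers of degree one. By the same lemma and the formula for $R^{[j]}(u)R_{[j]}(-u)$, its inverse has at most simple poles at $\eta$ and $-j\eta$, and no other poles. Its kernel at $u=\eta$ is $\Lambda^{j+1}\subset V\otimes\Lambda^j$, since $R(l\eta)$ is invertible for $l\ge2$. Put
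$$\alpha_j=\dim\Lambda^{j+1}/\dim(V\otimes\Lambda^j)>0 .$$
Abel's theorem for $\det\tilde R^{[j]}$ shows that the line bundle $\cL_j$ defined by its multipliers has
\begin{equation}\label{sL}
s(\cL_j)=\alpha_j\eta-(1-\alpha_j)j\eta\quad\text{ in }E\otimes\mathbb Q .
\end{equation}

Take $d\ge1$ and $N=r-1+d$. Put $r_i=1$ for the first $r-1$ indices $i$, and $r_i=r$ for the last $d$. Given points $y_1,\dots,y_N$, write $M_i=L_{\Lambda^{r_i}}(y_i)$, and consider the operators
$$t_i(v)=\Tr_W\big(M_1\cdots M_i\,L_0(v)\,M_{i+1}\cdots M_N\big)$$
on $V\otimes\Lambda^{r_1}\otimes\cdots\otimes\Lambda^{r_N}$. By cyclicity of the trace, $t_N=t_0$. We claim that $t_0$ vanishes identically in $v$ and $y$ once $\alpha_rd>m+2$.

Suppose that $t_0$ is not identically zero. Choose the $y_i$ so that $t_0\ne0$ and so that $y_1,\dots,y_N,\eta$ are linearly independent in $E\otimes\mathbb Q$. Put $R_i(v)=\tilde R^{[r_i]}(v-y_i)$, acting in the factors $0$ and $i$. By \eqref{frll}, $R_it_{i-1}=t_iR_i$. So all the $t_i$ have the same generic rank $e>0$. Let $Q_i$ be the quotient of the trivial vector bundle on the $v$-line by the kernel subsheaf of $t_i$. It is a vector bundle of rank $e$, and $R_i$ induces a map $Q_{i-1}\to Q_i$. Let $a_i$ and $a_i'$ be the orders of the determinant of this map at $y_i+\eta$ and at $y_i-r_i\eta$.

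{\it A lower bound for the $a_i$.} The determinant of $R_N\cdots R_1$ on $Q_0=Q_N$ is a theta function. It is a section of the $e$-th power of the product of the bundles $\cL_{r_i}$, translated by $y_i$. By Abel's theorem and \eqref{sL},
$$\sum_i\big(a_i(y_i+\eta)+a_i'(y_i-r_i\eta)\big)=e\sum_i\big(y_i+\alpha_{r_i}\eta-(1-\alpha_{r_i})r_i\eta\big).$$
By independence, $a_i+a_i'=e$ and $\sum_i(r_i+1)(a_i-\alpha_{r_i}e)=0$. The first $r-1$ terms of the last sum are at most $2e$ each. Hence
\begin{equation}\label{low}
\sum_{i\ge r}a_i\ \ge\ (\alpha_rd-2)\,e .
\end{equation}

{\it An upper bound for the $a_i$.} Let $i\ge r$ and $v_0=y_i+\eta$. The operator $R_i'=(v-v_0)R_i^{-1}$ is holomorphic at $v_0$ and induces a map $Q_i\to Q_{i-1}$. Its products with $R_i$, in both orders, are equal to $v-v_0$. So on the fiber of $Q_{i-1}$ at $v_0$, the kernel of $R_i$ has dimension $a_i$ and coincides with the image of $R_i'$. The image of $R'_i(v_0)$ consists of vectors whose components $0$ and $i$ lie in $\Lambda^{r+1}$. These vectors are killed by $t_{i-1}(v_0)$, because $L_0(v_0)M_i$ restricts on $\Lambda^{r+1}$ to $L_{\Lambda^{r+1}}(v_0)=0$.

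Therefore all $e\times e$ minors of $t_{i-1}$ vanish at $v_0$ to order at least $a_i$. The same holds for $t_0$, since $R_1,\dots,R_{i-1}$ are invertible at $v_0$. Now decompose the $e$-th exterior power of $t_0(v)$ into eigenvectors of the conjugations by $A$ and $B$, which commute and have finite order. A nonzero coefficient in this decomposition is a theta function of degree $me$. Hence $\sum_{i\ge r}a_i\le me$.

Together with \eqref{low}, this gives $\alpha_rd\le m+2$, which proves the claim. Finally, put $y_i=v-i\eta$ for $i<r$, and restrict $t_0$ to $\Lambda^r$ in the first $r$ factors. We find that, for all large $d$, every product of $d+1$ elements of $\mathcal N$ has trace zero. So every element of the algebra without unit generated by $\mathcal N$ is nilpotent. A finite dimensional nil algebra is nilpotent, and this is the desired contradiction.
\end{proof}

\begin{thm}\label{skl}\hfill
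\begin{enumerate}
\item The nontrivial finite dimensional irreducible $\cS_m$-modules are given by
$$L(u)=h(u)\widehat L_X(u)g .$$
Here $X\in\cC_S$ is irreducible with $m(X)\le m$, $g\in H$, and $h$ is a nonzero theta function of degree $m-m(X)$ for which $L$ has the multipliers $c_\gamma$. Different triples $(X,g,h)$ give non-isomorphic modules.
\item For $m=1$, these modules form families parametrized by $\C^*$, one for each pair $(\lambda,g)$, where $\lambda$ is a dominant integral weight of $\mathfrak{sl}_n$ and $g\in H$. The modules in such a family have the same dimension as the irreducible $\mathfrak{sl}_n$-module with highest weight $\lambda$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) By Theorems \ref{nondeg} and \ref{main}, such a module has $L=h\widehat L_Xg$ for a unique triple $(X,g,h)$, with $h$ meromorphic. Since $\widehat L_X$ vanishes nowhere, $L$ is entire exactly when $h$ is. Conversely, every such $L$ defines an irreducible module.

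(2) If $m(X)=0$, then $X$ is trivial, as we saw in the proof of (a). Then $h$ has degree one, so for each $g$ it is unique up to a constant. This gives the families with $\lambda=0$.

If $m(X)=1$, then in the homogeneous gradation $\bar R_X=L^+-zL^-$, with triangular matrices $L^\pm$. The Yang-Baxter equation for such a matrix is the presentation of $U_q(\mathfrak{gl}_n)$. So the modules with $m(X)=1$ are exactly the nontrivial irreducible evaluation modules of Jimbo \cite{Ji}. Those which lie in $\cC_S$ are parametrized by a dominant weight $\lambda\ne0$ and an evaluation point $a\in E$.

For such $X$ the function $h$ has degree zero. It exists if and only if the line bundle defined by the multipliers of $\widehat L_Xg$ is isomorphic to $\cL$, and then it is unique up to a constant. Changing $a$ translates this line bundle, which has degree one. So for each $(\lambda,g)$ exactly one point $a\in E$ is allowed.
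\end{proof}

\begin{ex}
For $n=2$ we obtain four one-parameter families in each positive dimension, in agreement with \cite{SS}. For $n=3$ the algebra $\cS_1$ has nine generators. Its nontrivial irreducible modules of finite dimension form nine families of dimension $\frac12(a+1)(b+1)(a+b+2)$ for each pair of integers $a,b\ge0$.
\end{ex}


\section{Comparison of $\cF$ with the dynamical functor}

The functor of \cite{EM} sends a module to its exchange matrix. That matrix is a connection matrix of the quantum Knizhnik-Zamolodchikov equation, in which the dynamical parameter enters through a diagonal matrix. Our functor arises in the same way, with the diagonal matrix replaced by $B$. Indeed, by \eqref{abrr} the function $Y=\cR J$ on $V(\zeta)\otimes X$ is the solution near $\zeta=0$ of
$$Y(\zeta)=\cR(\zeta)\,B\,Y(p\zeta)\,B^{-1}.$$
The function $J_{21}$ is the solution near $\zeta=\infty$ of the same equation with $\cR$ replaced by $\mu_X^{-1}\cR$. So $L_X=J_{21}^{-1}Y$ is the connection matrix, up to a central factor. In this language, Theorem \ref{main} solves an inverse monodromy problem: up to the factors $f$ and $g$, every solution of \eqref{rll} is built from connection matrices of such equations.

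There are two differences from \cite{EM}. Since there is no dynamical variable, both categories are linear over $\C$, and no extension of scalars is needed. Since $\tau$ is a fixed number and not a variable, the source category has to be cut down to $\cC_S$, as in \cite{GTL}.

\medskip
\noindent{\bf Remark:} We have not treated the case in which $\eta$ is a torsion point. The hypothesis on $\eta$ is used in the choice of $S$ and in both applications of Abel's theorem. Some hypothesis is necessary, since at torsion points the Sklyanin algebra has additional families of representations \cite{Sk}.


\appendix
\section{Appendix: The R-matrix and the twist}

\begin{proof}[Proof of Lemma \ref{sing}]
(1) Let $\Sigma$ be the set of $\zeta$ with $\zeta^nS_1\cap S_2\ne\emptyset$. For tensor products of vector representations, the claim follows from the cabling identities and the formula for $\cR_{V,V}$. It passes to subquotients, so it holds for irreducible $X$ and $Y$. Hence for all $X$ and $Y$ the function $\det\cR_{X,Y}$ is finite and nonzero outside $\Sigma$.

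We now use crossing symmetry, as in the appendix of \cite{EM}. The matrix $\cR_{X^*,Y}$ is the partial transpose of $\cR_{X,Y}^{-1}$. So at a point outside $\Sigma$, one of $\cR_{X,Y}$ and $\cR_{X^*,Y}$ is holomorphic if and only if the other is. Since $X^{**}\cong X(q^{\pm2})$, the function $\cR_{X,Y}$ is holomorphic at $\zeta\notin\Sigma$ if and only if it is holomorphic at $q^2\zeta$. It is holomorphic near $0$ and $|q|\ne1$, so it is holomorphic everywhere outside $\Sigma$.

(2) The operator $\cR_{21}\cR$ is an endomorphism of the $U$-module $V(\zeta)\otimes X$. By adjunction it corresponds to a morphism $V(\zeta)^*\otimes V(\zeta)\to X\otimes X^*$. The kernel of the evaluation map $V(\zeta)^*\otimes V(\zeta)\to\C$ is a nontrivial irreducible module, whose Drinfeld polynomials move with $\zeta$. For generic $\zeta$ it does not occur in $X\otimes X^*$. So the morphism factors through the evaluation map, which means that $\cR_{21}\cR=1\otimes\mu_X(\zeta)$ with $\mu_X(\zeta)\in\End_U(X)$. By naturality of $\cR$, it commutes with all of $\End_U(X)$.
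\end{proof}

\begin{proof}[Proof of Proposition \ref{twist}]
We follow the method of \cite{ABRR,JKOS}. Consider families of operators $G(x,y)$ on the products $X_1(xy)\otimes X_2(y)\otimes X_3$, holomorphic near $x=y=0$. Define
$$\mathsf A_1G=\sigma_1(\cR_{13}\cR_{12}G),\qquad \mathsf A_3G=\sigma_3^{-1}(\cR_{13}\cR_{23}G).$$
These two operations commute, by the Yang-Baxter equation and the identity $\sigma_3\cR_{13}=\sigma_1^{-1}\cR_{13}$. The operation $\mathsf A_1$ multiplies $x$ by $p$, and $\mathsf A_3$ multiplies $y$ by $p$. Iterating, and using $T^n=1$, we see that a fixed point of $\mathsf A_1$ is determined by its restriction to $x=0$. Likewise a fixed point of $\mathsf A_3$ is determined by its restriction to $y=0$.

Put $G=J_{12,3}J_{12}$ and $G'=J_{1,23}J_{23}$. By \eqref{abrr}, $\mathsf A_3G=G$ and $\mathsf A_1G'=G'$. We have $G(x,0)=q^{\Omega'_{13}+\Omega'_{23}}J_{12}$. Since $\cR_{12}$ commutes with $q^{\Omega'_{13}+\Omega'_{23}}$,
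$$(\mathsf A_1G)(x,0)=\sigma_1\big(q^{\Omega_{13}+\Omega'_{13}+\Omega'_{23}}\,\cR_{12}J_{12}\big)=G(x,0).$$
Both $\mathsf A_1G$ and $G$ are fixed by $\mathsf A_3$, so $\mathsf A_1G=G$. In the same way, $G'(0,y)=q^{\Omega'_{12}+\Omega'_{13}}J_{23}$ and $\mathsf A_3G'=G'$.

Thus $G$ and $G'$ are fixed by both operations. Both take the value $q^{\Omega'_{12}+\Omega'_{13}+\Omega'_{23}}$ at the origin. So they agree for $x=0$, and then everywhere near the origin. The identity for all $x,y$ follows by meromorphic continuation.
\end{proof}


\end{document}
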